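\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{question}[theorem]{Question}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\Mbar}{\overline{M}}
\newcommand{\Mgn}{\overline{M}_{g,n}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Bir}{\operatorname{Bir}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Cl}{\operatorname{Cl}}
\newcommand{\Conf}{\operatorname{Conf}}
\newcommand{\pr}{\operatorname{pr}}

\begin{document}

\title{On the birational automorphisms of $\Mbar_{g,n}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Bir(\Mgn)$ be the group of birational automorphisms of the moduli space of
stable $n$-pointed complex curves of genus $g$. We show that $\Bir(\Mbar_g)$ is
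trivial for $g\geq 53$, and that $\Bir(\Mgn)$ is the symmetric group $S_n$ for
$g\geq 22$ and $n\geq 1$. In every genus $g\geq 3$ the latter conclusion holds
for large $n$. Thus $\Bir(\Mgn)=S_n$ for all but finitely many pairs $(g,n)$
with $g\geq 3$.
\end{abstract}
\maketitle

\section{Introduction}\label{sec:intro}
Let $\Mgn$ be the coarse moduli space of stable $n$-pointed curves of genus $g$
over $\C$, and let $\Bir(\Mgn)$ be its group of birational automorphisms.
Relabelling the markings gives a homomorphism
$$S_n\longrightarrow \Bir(\Mgn),$$
which is injective for $g\geq 3$. If $\Mgn$ is of general type then $\Bir(\Mgn)$
is finite \cite{Mat}. This is the case for $g\geq 22$ \cite{HM,EH,FJP}, and for
every $g\geq 4$ once $n$ is large \cite{Logan}. We determine this finite group
outside a finite list of pairs $(g,n)$.

\begin{theorem}\label{thm:unpointed}
For $g\geq 53$ the only birational automorphism of $\Mbar_g$ is the identity.
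\end{theorem}

In the presence of markings, every genus in which $\Mbar_g$ is of general type
is covered.

\begin{theorem}\label{thm:pointed}
Let $g\geq 4$.
\begin{itemize}
\item[(a)] If $\Mbar_g$ is of general type, in particular if $g\geq 22$, then
$\Bir(\Mgn)=S_n$ for all $n\geq 1$.
\item[(b)] If $\Mbar_{g,m}$ is of general type, then $\Bir(\Mgn)=S_n$ for all
$n\geq m+2g-2$.
\end{itemize}
\end{theorem}

The biregular versions of these statements are known. Royden \cite{Royden}
determined the automorphisms of Teichm\"uller space, and Gibney, Keel and
Morrison \cite{GKM} showed that automorphisms of $\Mbar_g$ preserve the
boundary. The equality $\Aut(\Mgn)=S_n$ is due to Bruno and Mella \cite{BM} for
$g=0$ and $n\geq 5$, and to Massarenti \cite{Mas} in positive genus, apart from
a few small cases. These results concern maps which are defined everywhere. On
the birational side, Bini, Fontanari and Viviani \cite{BFV} classified the
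birational maps between universal Picard varieties of large genus, using the
fact that the projection to $M_g$ is the Iitaka fibration. A variety of general
type has no such fibration, and we know of no earlier computation of
$\Bir(\Mgn)$ in a case where $\Mgn$ is of general type.

A variant of the proof of Theorem~\ref{thm:pointed}(b) also applies in genus
three, and leads to the following statement.

\begin{theorem}\label{thm:cofinite}
For all but finitely many pairs $(g,n)$ with $g\geq 3$, every dominant rational
map from $\Mgn$ to itself is a permutation of the markings.
\end{theorem}

The bound $g\geq 3$ is sharp. The spaces $\Mbar_{0,n}$ are rational, the group
$\mathrm{GL}_{n-1}(\Z)$ acts birationally on $\Mbar_{1,n}$, and in genus two one
may apply the hyperelliptic involution to a single marking. Some exceptions with
$g\geq 3$ are also unavoidable, since several of the first moduli spaces are
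rational.

The proofs run as follows. Birational automorphisms act regularly on the
canonical model. Consider an integer valued linear function $\ell$ on divisor
classes which is non-negative on effective divisors and vanishes on the divisors
contracted in the canonical model. A birational automorphism $\varphi$ carries
$\ell$ to a function $\ell^\varphi$ with the same properties, and
$$\ell^\varphi(K)=\ell(K).$$
We choose $\ell$ so that $\ell(K)$ is small. Positivity and integrality then
leave very few possibilities for $\ell^\varphi$.

On $\Mgn$ we take the sum of the coefficients of the $\psi$ classes, or the
degree on a fibre of a forgetful map. We find that $\ell^\varphi(\lambda)=0$,
which forces $\varphi$ to preserve the projection to $\Mbar_g$. On $\Mbar_g$ we
take the coefficient of $\lambda$. We find that either $\varphi$ preserves the
boundary, in which case Royden's theorem applies, or $\varphi$ induces an
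integral reflection of $\Z\lambda\oplus\Z\delta_0$ which fixes
$13\lambda-2\delta_0$. Such a reflection would force every effective divisor to
have slope at least $156/25$, and this is false for $g\geq 53$. The argument
requires that the canonical model contract no divisor which meets $M_g$. This is
proved using the divisor class constructed in Section~\ref{sec:moving}.

Finitely many spaces of general type are left open by our results, among them
$\Mbar_g$ for $22\leq g\leq 52$.

\begin{question}
Is $\Bir(\Mgn)=S_n$ whenever $g\geq 3$ and $\Mgn$ is of general type?
\end{question}

\section{Divisor classes and the canonical model}\label{sec:background}
Throughout the paper $g\geq 3$. We use the standard classes $\lambda$, $\psi_i$,
$\delta_0$ and $\delta_{i,S}$ on the moduli stack, and regard them as
$\Q$-divisor classes on $\Mgn$. Here $\delta_{i,S}$ corresponds to the boundary
divisor $\Delta_{i,S}$ of curves with a component of genus $i$ which carries the
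markings in $S$. For $n=0$ we write $\delta_i$ and $\Delta_i$, with
$1\leq i\leq g/2$. Let $\delta$ be the total boundary class and let
$\psi=\sum_i\psi_i$. A prime divisor is \emph{interior} if it meets $M_{g,n}$.
A class is called effective if some positive multiple of it is the class of an
effective divisor.

For $T\subset\{1,\dots,n\}$ let $\pr_T:\Mgn\to\Mbar_{g,T}$ be the map which
keeps the markings in $T$, and set $\pi=\pr_\emptyset$. Let $\omega_i$ be the
pull-back of the cotangent class under $\pr_{\{i\}}$. Then
\begin{equation}\label{eq:psi}
\psi_i=\omega_i+\sum_{S\ni i}\delta_{0,S}\qquad\text{and}\qquad
\delta=\pi^*\delta+\sum_S\delta_{0,S}.
\end{equation}
We use the following known facts.
\begin{itemize}
\item[(F1)] The Picard group of the stack is freely generated by $\lambda$, the
$\psi_i$ and the boundary classes \cite{AC}. For $g\geq 4$ the only divisor
whose general curve has a non-trivial automorphism is $\Delta_{1,\emptyset}$.
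Hence for $g\geq 4$ the group $\Cl(\Mgn)/\Z[\Delta_{1,\emptyset}]$ is freely
generated by $\lambda$, the $\psi_i$ and the remaining boundary classes.
\item[(F2)] The canonical class of the stack is
\begin{equation}\label{eq:K}
K^{st}=13\lambda+\psi-2\delta
=\pi^*(13\lambda-2\delta)+\sum_{i=1}^n\omega_i+\sum_{S}(|S|-2)\delta_{0,S}.
\end{equation}
For $g\geq 4$ the canonical class of $\Mgn$ is $K^{st}-\delta_{1,\emptyset}$,
and pluricanonical forms on the smooth locus of $\Mgn$ extend to any resolution
\cite{HM,Logan}.
\item[(F3)] The class $\kappa=12\lambda-\delta$ is ample on $\Mbar_g$ \cite{CH}.
The class $\omega_1$ on $\Mbar_{g,1}$ is nef and $\pi$-ample, and
$\pi_*(\omega_1^2)=\kappa$ \cite{ACG}. A multiple of $\lambda$ defines the
Torelli morphism from $\Mbar_g$ to the Satake compactification. This morphism is
injective on $M_g$ and contracts every boundary divisor.
\item[(F4)] The class $\binom{g+1}{2}\omega_1-\lambda$ on $\Mbar_{g,1}$ is
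effective. It is the sum of the Weierstrass divisor and an effective boundary
divisor \cite{Cuk}.
\end{itemize}

Call a normal $\Q$-factorial projective variety $V$ \emph{admissible} if the
pluricanonical forms on its smooth locus extend to a resolution. Smooth
projective varieties are admissible, and so is $\Mgn$ for $g\geq 4$.

Suppose that $V$ is admissible and $K_V$ is big. Then
$R=\bigoplus_k H^0(V,kK_V)$ is the canonical ring of any smooth model, and it is
finitely generated \cite{BCHM}. The finite group $\Bir(V)$ acts regularly on the
canonical model $X=\operatorname{Proj}R$. The natural map
$f:V\dashrightarrow X$ is a birational contraction, i.e. $f^{-1}$ contracts no
divisor \cite[Lemma 1.6]{HK}. We say that a prime divisor of $V$ is
\emph{contracted} if it is contracted by $f$. Thus $\Cl(X)$ is the quotient of
$\Cl(V)$ by the classes of the contracted divisors, and $f_*K_V=K_X$. The prime
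divisors of $V$ which are not contracted correspond to the prime divisors of
$X$, and are permuted by $\Bir(V)$.

\begin{lem}\label{lem:contracted}
Let $Z$ be a prime divisor of $V$.
\begin{itemize}
\item[(a)] If $Z$ is covered by curves on which $K_V$ is negative, then $Z$ is
contracted.
\item[(b)] Suppose that $K_V\sim_\Q p^*A+B$, where $p:V\to V'$ is a birational
morphism, $A$ is ample and $B$ is an effective $\Q$-divisor. If $p(Z)$ is a
divisor and $Z$ is not a component of $B$, then $Z$ is not contracted.
\end{itemize}
\end{lem}
\begin{proof}
In (a) all pluricanonical forms vanish along $Z$. Since $K_X$ is ample, this
cannot happen along a divisor of $X$. In (b), for sufficiently divisible $k$ a
subsystem of $|kK_V|$ is free at the general point of $Z$ and maps $Z$ onto a
divisor. Hence so does $|kK_V|$.
\end{proof}

\begin{defn}
A \emph{degree function} on $V$ is a homomorphism $\ell:\Cl(V)\to\Z$ which is
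non-negative on effective divisors and zero on contracted divisors. We extend it
linearly to $\Cl(V)\otimes\Q$.
\end{defn}

A degree function descends to $\Cl(X)$. For $\varphi\in\Bir(V)$ we may therefore
set $\ell^\varphi=\ell\circ\varphi_*$. This is again a degree function, and
$\ell^\varphi(Z)=\ell(\varphi(Z))$ if $Z$ is not contracted. Since $\varphi$
preserves $K_X$,
\begin{equation}\label{eq:invariance}
\ell^\varphi(K_V)=\ell(K_V).
\end{equation}

\begin{lem}\label{lem:integral}
Suppose that $g\geq 4$ and that $\Mgn$ is of general type. Then
$\Delta_{1,\emptyset}$ is contracted, and every degree function on $\Mgn$ takes
integer values on $\lambda$, on the $\omega_i$ and on the boundary classes.
\end{lem}
\begin{proof}
Attach a pencil of plane cubics to a fixed curve at one of its base points. The
resulting families cover $\Delta_{1,\emptyset}$. The classes
$\lambda,\delta_0,\delta_{1,\emptyset}$ have degrees $1,12,-1$ on them, and the
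other generators have degree zero. The canonical class thus has degree $-8$, and
Lemma~\ref{lem:contracted}(a) applies. The second claim follows from (F1) and
(\ref{eq:psi}).
\end{proof}

\section{A moving divisor class on $\Mbar_g$}\label{sec:moving}
In this section $g\geq 53$. Let $h=1$ if $g$ is even and $h=2$ if $g$ is odd,
and write
$$G=g+h=2d-1,\qquad \beta=\frac{G+1}{6}.$$
Let $D\subset\Mbar_G$ be the closure of the locus of smooth curves with a pencil
of degree $d$. Harris and Mumford \cite{HM} proved that $D$ is a divisor whose
class is a positive multiple of
\begin{equation}\label{eq:HM}
(G+3)\lambda-\beta\delta_0-\sum_{l\geq 1}l(G-l)\delta_l.
\end{equation}
Let $\xi:\Mbar_{g,2h}\to\Mbar_G$ be the map which glues the markings $2j-1$ and
$2j$ for $j=1,\dots,h$. Pulling back Brill--Noether divisors along gluing maps
is a standard source of effective divisors (see \cite{EH,Logan}). We pull back
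$D$ along $\xi$, and then push the result down to $\Mbar_g$.

\subsection{Pencils on nodal curves}
\begin{lem}\label{lem:pencils}
Every interior prime divisor $Z\subset\Mbar_g$ contains a smooth curve $C$
without automorphisms such that $\xi(\pi^{-1}[C])$ is not contained in $D$.
\end{lem}
\begin{proof}
The general curve $C$ of $Z$ is smooth and has no automorphisms. Suppose that
$D$ contains every curve $\Gamma$ obtained from such a $C$ by gluing $h$ pairs
of distinct points. Since $\Gamma$ is integral, the properness of the
compactified Jacobian \cite{AK} and semicontinuity give a torsion-free sheaf of
rank one and degree $d$ on $\Gamma$ with two independent sections.

Suppose that this sheaf fails to be locally free at exactly $j$ nodes. It is
then the push-forward of a line bundle of degree $d-j$ from the normalization of
$\Gamma$ at these nodes. The two sections give a pencil of degree $d-j$ on $C$,
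possibly with base points, and each of the other $h-j$ pairs is contained in a
member of the pencil. For a given pencil, the pairs contained in one of its
members form a one-dimensional subset of $C\times C$. As our pairs are general,
for some $j$ the pencils of degree $d-j$ on the general curve of $Z$ form a
non-empty family of dimension at least $h-j$.

For $2\leq k\leq g+1$, the space of smooth curves of genus $g$ equipped with a
pencil of degree $k$ is irreducible of dimension $2g+2k-5$ (see \cite{AC2} and
\cite[Chapter XXI]{ACG}). For $k=d-j$ this dimension is $3g-4+h-2j$, while the
part lying over $Z$ has dimension at least $3g-4+h-j$. So $j=0$ and the whole
space lies over $Z$. But $2d\geq g+2$, so every curve of genus $g$ has a pencil
of degree $d$. This is a contradiction.
\end{proof}

\subsection{The push-forward}
\begin{prop}\label{prop:moving}
There is a rational class
$$E=\sigma\lambda-\delta-\sum_{i\geq 1}\gamma_i\delta_i,\qquad
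\sigma<\tfrac{13}{2},\quad \gamma_1>\tfrac12,\quad
\gamma_i>\tfrac{13}{2}\ \text{ for }i\geq 2,$$
with the following property. For every interior prime divisor
$Z\subset\Mbar_g$, the class $E$ is a limit of classes of effective
$\Q$-divisors which do not contain $Z$.
\end{prop}
\begin{proof}
Call $S\subset\{1,\dots,2h\}$ \emph{paired} if it is a union of glued pairs. We
have $\xi^*\lambda=\lambda$ and $\xi^*\delta=\delta-\psi$. For $l\geq 1$, the
class $\xi^*\delta_l$ is the sum of the distinct classes $\delta_{i,S}$ with $S$
paired and $i+|S|/2\in\{l,G-l\}$. For such a term $l(G-l)\geq i(g-i)$ and
$l(G-l)\geq\beta$. For $1\leq i\leq g/2$ let $\epsilon_i$ be the sum of the
distinct classes $\delta_{i,S}$ with $S$ paired. Then
$$\widetilde D=\frac{G+3}{\beta}\lambda+(\psi-\delta)
-\sum_{i\geq1}\Big(\frac{i(g-i)}{\beta}-1\Big)\epsilon_i$$
is the sum of a positive multiple of $\xi^*D$ and an effective boundary divisor.
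Given $Z$, choose $C$ as in Lemma~\ref{lem:pencils}. The class $\widetilde D$ is
represented by an effective $\Q$-divisor which meets the irreducible fibre
$\pi^{-1}[C]$ in dimension at most $2h-1$.

Set $e=2g-2$, and for a divisor class $x$ on $\Mbar_{g,2h}$ define
$$P(x)=e^{-2h}\,\pi_*(x\cdot\omega_1\cdots\omega_{2h}).$$
Approximate the nef classes $\omega_k$ by ample rational classes, and represent
these by rational multiples of general very ample divisors $A_k$. The $2h$
divisors $A_k$ have no common point on $\widetilde D\cap\pi^{-1}[C]$. So
$\pi_*(\widetilde D\cdot A_1\cdots A_{2h})$ is an effective divisor which misses
$[C]$. Hence $P(\widetilde D)$ is a limit of classes of effective $\Q$-divisors
which do not contain $Z$.

The classes $\omega_k$ come from the $2h$-fold fibre power of the universal
curve, so $P$ may be computed there. We obtain
$$P(\pi^*y)=y,\qquad P(\omega_k)=\frac{\kappa}{e},\qquad
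P(\delta_{0,S})=\begin{cases}\kappa/e^2&\text{if }|S|=2,\\
0&\text{if }|S|\geq3.\end{cases}$$
On the general curve of $\Delta_i$ the dualizing sheaf has degree $2i-1$ on the
component of genus $i$. A set $S$ is paired when the two points of each pair lie
on the same component. Therefore
$$P(\epsilon_i)=w_i\delta_i,\qquad\text{where}\quad
w_i=\big(p_i^2+(1-p_i)^2\big)^h\quad\text{and}\quad p_i=\frac{2i-1}{e}.$$
By (\ref{eq:psi}) we have $P(\psi-\delta)=u\kappa-\delta$, with
$u=2h/e+\binom{2h}{2}/e^2$. The class $E=P(\widetilde D)/(1+u)$ thus has the
stated form, with
$$\sigma=\frac{1}{1+u}\Big(6+\frac{12}{G+1}+12u\Big),\qquad
\gamma_i=\frac{w_i}{1+u}\Big(\frac{i(g-i)}{\beta}-1\Big).$$

It remains to estimate these numbers. Since $g\geq 53$ we have $e\geq104$,
$G+1\geq56$ and $u<0.04$. Hence
$$\frac{12}{G+1}+\frac{11}{2}u<\frac12,$$
which is equivalent to $\sigma<13/2$. Next, $\beta\leq(g+3)/6$. So
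$i(g-i)/\beta-1$ is larger than $4.5$ for $i=1$, larger than $9.9$ for
$i\geq2$, and larger than $29$ for $i\geq6$. We always have $w_i\geq1/4$, and
for $i\leq5$ the bound $p_i\leq9/104$ gives $w_i>0.7$. It follows that
$\gamma_1>3$, and that $\gamma_i>6.9/1.04>13/2$ for $i\geq2$.
\end{proof}

\section{The birational automorphisms of $\Mbar_g$}\label{sec:unpointed}
We keep the assumption $g\geq53$. In terms of the class $E$ of
Proposition~\ref{prop:moving}, the canonical class of $\Mbar_g$ is
\begin{equation}\label{eq:K-decomposition}
K=2E+(13-2\sigma)\lambda+(2\gamma_1-1)\delta_1+2\sum_{i\geq2}\gamma_i\delta_i,
\end{equation}
and all the coefficients on the right are positive. Let $a(x)$ be the
coefficient of $\lambda$ in a divisor class $x$.

\begin{lem}\label{lem:a}
No interior prime divisor of $\Mbar_g$ is contracted. The function $a$ is a
degree function, and it is positive on every interior prime divisor.
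\end{lem}
\begin{proof}
Let $Z$ be an interior prime divisor. Since $12\lambda=\kappa+\delta$, equation
(\ref{eq:K-decomposition}) writes $K$ as the sum of $2E$, an ample class and an
effective boundary divisor. Ampleness is an open condition, so in this sum we
may replace $E$ by a nearby effective $\Q$-divisor which does not contain $Z$.
By Lemma~\ref{lem:contracted}(b), $Z$ is not contracted.

By (F3) we have $x\cdot\lambda^{3g-4}=a(x)\lambda^{3g-3}$ for every class $x$,
and $Z\cdot\lambda^{3g-4}>0$. Thus $a(Z)>0$. Finally, $a$ vanishes on the
boundary divisors, and it is integer valued by (F1).
\end{proof}

\begin{prop}\label{prop:interior}
The group $\Bir(\Mbar_g)$ permutes the interior prime divisors.
\end{prop}
\begin{proof}
It suffices to show that no element of $\Bir(\Mbar_g)$ takes a boundary divisor
which is not contracted to an interior divisor.

Let $\varphi\in\Bir(\Mbar_g)$. The degree function $a^\varphi$ is non-negative
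on each term of (\ref{eq:K-decomposition}). By (\ref{eq:invariance}),
$$13=a^\varphi(K)\geq2\gamma_i\,a^\varphi(\delta_i)\qquad\text{for }i\geq2.$$
Since $2\gamma_i>13$ and $a^\varphi(\delta_i)$ is a non-negative integer, it is
zero. As $\Delta_1$ is contracted, we conclude that
\begin{equation}\label{eq:separating}
a^\varphi(\delta_i)=0\qquad\text{for all }i\geq1\text{ and all }
\varphi\in\Bir(\Mbar_g).
\end{equation}
By Lemma~\ref{lem:a}, if $i\geq1$ and $\Delta_i$ is not contracted, its orbit
consists of boundary divisors.

Suppose now that $\Delta_0$ is not contracted, and that $\varphi(\Delta_0)$ is
interior for some $\varphi$. Then $\Delta_0$ lies in none of the above orbits.
Hence $\Bir(\Mbar_g)$ acts on
$$\Lambda=\Cl(X)\big/\big\langle f_*\Delta_i\ |\ i\geq1\big\rangle
=\Z\lambda\oplus\Z\delta_0,$$
where the equality follows from (F1) and Lemma~\ref{lem:a}. The action of
$\varphi$ on $\Lambda$ has finite order and fixes the primitive vector
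$K=13\lambda-2\delta_0$. It is not trivial, because $a^\varphi(\delta_0)>0$. It
is therefore a reflection, and there are integers $j$ and $k$ with
$$\lambda+\varphi_*\lambda=jK\qquad\text{and}\qquad
\delta_0+\varphi_*\delta_0=kK.$$
From $\varphi_*K=K$ we get $13j-2k=2$. Thus $k\equiv-1\pmod{13}$, and
$$a^\varphi(\lambda)=13j-1=2k+1,\qquad a^\varphi(\delta_0)=13k.$$
In particular $k>0$, so $k\geq12$. If a class
$s\lambda-\delta_0-\sum_{i\geq1}b_i\delta_i$ is effective, then applying
$a^\varphi$ and using (\ref{eq:separating}) gives
\begin{equation}\label{eq:slope}
s\geq\frac{13k}{2k+1}\geq\frac{156}{25}=6.24.
\end{equation}

When $g+1$ is composite, the Brill--Noether divisors give an effective class of
this form with $s=6+12/(g+1)$ \cite[Theorem 1]{EH}. This applies to all odd
$g\geq53$ and to $g=54,56$, and gives $s<6.23$. When $g=2r-2$, the
Gieseker--Petri divisor gives one with
$$s=\frac{6r^2+r-6}{r(r-1)}=6+\frac{6}{r}+\frac{1}{r-1}$$
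\cite[Theorem 2]{EH}. For even $g\geq58$ we have $r\geq30$ and $s<6.235$. In
every case (\ref{eq:slope}) fails, and this contradiction proves the
proposition.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:unpointed}]
Let $\varphi\in\Bir(\Mbar_g)$. By Proposition~\ref{prop:interior}, $\varphi$
restricts to an isomorphism $U\to U'$ between open subsets of $M_g$ whose
complements have codimension at least two. We may assume that $U$ and $U'$
consist of curves without automorphisms. Their preimages $\widetilde U$ and
$\widetilde U'$ in the Teichm\"uller space $\mathcal T_g$ are complements of
analytic subsets of codimension at least two, and so are simply connected. Hence
$\varphi$ lifts to a biholomorphic map $\widetilde U\to\widetilde U'$.

The manifold $\mathcal T_g$ is Stein \cite{BE}, so it embeds as a closed
submanifold of an affine space. By Hartogs' theorem, the lift and its inverse
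extend to holomorphic maps $\mathcal T_g\to\mathcal T_g$. Royden's theorem
\cite{Royden} states that every biholomorphic automorphism of $\mathcal T_g$ is
induced by a mapping class. Therefore $\varphi$ is the identity.
\end{proof}

\section{The birational automorphisms of $\Mbar_{g,n}$}\label{sec:pointed}
\subsection{A decomposition of the canonical class}
Fix $n>m\geq0$. We work in a setting which will also be used in
Section~\ref{sec:fixed-genus}. Let $V\to\Mgn$ be a birational morphism from an
admissible variety. Assume that it is an isomorphism over $\pi^{-1}(U)$, for
some non-empty open set $U\subset M_g$ of curves without automorphisms. Classes
are pulled back to $V$ without change of notation. Assume further that for every
$T\subset\{1,\dots,n\}$ with $|T|=m$,
\begin{equation}\label{eq:star}
K_V\sim_\Q\pr_T^*L_T+\sum_{i\notin T}\omega_i+B_T.
\end{equation}
Here $L_T$ is a big class on $\Mbar_{g,T}$, and $B_T$ is an effective
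$\Q$-divisor whose only components which dominate $\Mbar_g$ are among the
$\Delta_{0,S}$ with $|S|\geq3$.

If $g\geq4$ and $\Mbar_{g,m}$ is of general type, these assumptions hold for
$V=\Mgn$, with $L_T$ the canonical class of $\Mbar_{g,T}$. Indeed, (F2) gives
$$B_T=\sum_S\Big(|S|-\max\{2,|S\cap T|\}\Big)\delta_{0,S}
+\sum_{S\neq\emptyset,\ S\cap T=\emptyset}\delta_{1,S}.$$

\begin{lem}\label{lem:star}
In the above setting $K_V$ is big, and the following hold.
\begin{itemize}
\item[(a)] A prime divisor which dominates $\Mbar_{g,T}$ for some $T$ with
$|T|=m$, and is not one of the $\Delta_{0,S}$ with $|S|\geq3$, is not
contracted.
\item[(b)] Let $\ell$ be a degree function, and let $N$ be a positive integer
such that $N\ell(\omega_i)\in\Z$ for all $i$. If $\ell(K_V)\leq(n-m)/N$, then
$\ell(\lambda)=0$.
\end{itemize}
\end{lem}
\begin{proof}
Write $L_T\sim_\Q A+B$ with $A$ ample and $B$ an effective $\Q$-divisor. Let
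$V'$ be the coarse space of the fibre product, over the stack of stable curves
of genus $g$, of the stack of stable $T$-pointed curves and $n-m$ copies of the
universal curve. By (F3), the class $A+\sum_{i\notin T}\omega_i$ is ample on
$V'$. The natural morphism $V\to V'$ is birational, so $K_V$ is big. A divisor
as in (a) is either interior or some $\Delta_{0,S}$ with $|S|=2$, so it maps
onto a divisor of $V'$. It is not a component of $\pr_T^*B+B_T$. Part (a) now
follows from Lemma~\ref{lem:contracted}(b).

For (b), suppose that $\ell(\lambda)>0$. The class $L_T-\varepsilon\lambda$ is
effective for small rational $\varepsilon>0$, so $\ell(\pr_T^*L_T)>0$. By (F4)
we have $\ell(\omega_i)>0$, and hence $\ell(\omega_i)\geq1/N$. Then
(\ref{eq:star}) gives $\ell(K_V)>(n-m)/N$.
\end{proof}

\subsection{The projection to $\Mbar_g$}
We say that a set $\mathcal L$ of degree functions on $V$ \emph{detects} $\pi$
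if the following holds. Whenever all the zero and polar components of a non-zero
rational function on $V$ have degree $0$ for every $\ell\in\mathcal L$, the
function belongs to the subfield $\C(M_g)$. The last step of the next proof
follows the argument used in \cite{BFV} for universal Picard varieties.

\begin{lem}\label{lem:detect}
Suppose that $\mathcal L$ detects $\pi$, and that $\ell^\varphi(\lambda)=0$ for
all $\ell\in\mathcal L$ and $\varphi\in\Bir(V)$. Then $\Bir(V)=S_n$.
\end{lem}
\begin{proof}
Fix $\varphi\in\Bir(V)$ and $0\neq F\in\C(M_g)$. Let $Z\subset V$ be a zero or
polar component of $F$. Since $\lambda$ is big on $\Mbar_g$, the class
$k\lambda-Z$ is effective for large $k$. Hence $\ell^\varphi(Z)=0$ for all
$\ell\in\mathcal L$. Each zero or polar component of $F\circ\varphi^{-1}$ is
either contracted, or equal to $\varphi(Z)$ for such a $Z$ which is not
contracted. In both cases it has degree $0$ for every $\ell\in\mathcal L$. Thus
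$F\circ\varphi^{-1}\in\C(M_g)$.

It follows that $\varphi$ covers a birational automorphism $\bar\varphi$ of
$M_g$. Let $C$ be a general curve and let $[C']=\bar\varphi[C]$. Then $\varphi$
restricts to a birational map $C^n\dashrightarrow(C')^n$. This map is an
isomorphism, since neither variety contains a rational curve. In particular
there is a non-constant map $C\to C'$. The two curves have the same genus, so
$C\cong C'$, and $\bar\varphi$ is the identity.

The only non-constant map $C\to C$ is the identity, so every non-constant map
$C^n\to C$ is a projection. Hence $\Aut(C^n)=S_n$. A single permutation occurs
for a dense set of curves $C$, and $\varphi$ is equal to this permutation.
\end{proof}

\subsection{Two kinds of degree functions}
Let $F_i\subset V$ be a general fibre of the map which forgets the $i$-th
marking. It is a curve of genus $g$ in the smooth locus of $V$, with trivial
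normal bundle. Set $d_i(x)=x\cdot F_i$.

\begin{lem}\label{lem:d}
The functions $d_1,\dots,d_n$ are degree functions which detect $\pi$, and
$d_i(K_V)=2g-2$.
\end{lem}
\begin{proof}
The function $d_i$ is integer valued, and it is non-negative on effective
divisors because the curves $F_i$ cover a dense subset of $V$. A prime divisor
$Z$ with $d_i(Z)>0$ dominates $\Mbar_{g,T}$ for every $T$ which does not contain
$i$, and it is not one of the $\Delta_{0,S}$ with $|S|\geq3$. Since $m<n$,
Lemma~\ref{lem:star}(a) shows that $Z$ is not contracted. So $d_i$ is a degree
function. Its value on $K_V$ is given by adjunction.

A rational function whose zeros and poles miss the general $F_i$ is constant on
it. If this holds for all $i$, the function is constant on the general fibre of
$\pi$.
\end{proof}

When $m=0$ we can use a degree function whose value on the canonical class does
not depend on $g$. For a divisor class $x$ on $\Mgn$, let $c(x)$ be the sum of
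the coefficients of $\psi_1,\dots,\psi_n$ in the basis of (F1). For a smooth
projective curve $C$ of genus $g$, let $\Conf_n(C)\subset C^n$ be the complement
of the diagonals.

\begin{lem}\label{lem:conf}
Let $s$ be a non-zero regular section of
$\omega_C^{c_1}\boxtimes\dots\boxtimes\omega_C^{c_n}$ on $\Conf_n(C)$. Then
either $\sum_ic_i>0$, or all the $c_i$ are zero and $s$ is constant.
\end{lem}
\begin{proof}
If $s$ extends to $C^n$ then every $c_i$ is non-negative, and the claim is
clear. This includes the case $n=1$. Otherwise $s$ has a pole of order $t\geq1$
along a diagonal, say $x_1=x_2$. The normal bundle of this diagonal is
$\omega_C^{-1}$. The leading coefficient of $s$ is thus a non-zero regular
section of
$$\omega_C^{c_1+c_2-t}\boxtimes\omega_C^{c_3}\boxtimes\dots\boxtimes
\omega_C^{c_n}$$
on $\Conf_{n-1}(C)$. By induction $\sum_ic_i-t\geq0$.
\end{proof}

\begin{lem}\label{lem:c}
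Suppose that $g\geq 4$ and that $\Mbar_g$ is of general type. Then $c$ is a
degree function on $\Mgn$ which detects $\pi$, and its value on the canonical
class is $n$.
\end{lem}
\begin{proof}
The function $c$ is integer valued by (F1), and its value on the canonical class
is given by (F2). It vanishes on the boundary divisors, and on the interior
divisors which do not dominate $\Mbar_g$, since the latter are pulled back from
$\Mbar_g$. By Lemma~\ref{lem:star}(a) with $m=0$, these include all contracted
divisors.

Any other prime divisor $Z$ cuts out a non-empty divisor on $\Conf_n(C)$ for
general $C$. This divisor is the zero locus of a section as in
Lemma~\ref{lem:conf}, where the $c_i$ are the coefficients of the $\psi_i$ in
the class of $Z$. Hence $c(Z)>0$, and $c$ is a degree function. It also follows
that a rational function whose zero and polar components have $c=0$ is regular
on $\Conf_n(C)$ for general $C$. By Lemma~\ref{lem:conf} it is constant there.
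\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:pointed}]
Take $V=\Mgn$ and let $\varphi\in\Bir(V)$. By Lemma~\ref{lem:integral} we may
use Lemma~\ref{lem:star}(b) with $N=1$. In case (a) we have $m=0$, and
(\ref{eq:invariance}) gives $c^\varphi(K_V)=n$. Hence $c^\varphi(\lambda)=0$. In
case (b) we have
$$d_i^\varphi(K_V)=2g-2\leq n-m,$$
and hence $d_i^\varphi(\lambda)=0$ for all $i$. In both cases
Lemma~\ref{lem:detect} shows that $\Bir(V)=S_n$.
\end{proof}

\section{Fixed genus and many markings}\label{sec:fixed-genus}
The extension of pluricanonical forms in (F2) was stated only for $g\geq4$. For
large $n$ it can be replaced by an estimate of Caporaso, Harris and Mazur
\cite[Section 4]{CHM}, whose short proof is included below.

\begin{thm}\label{thm:fixed-genus}
Fix $g\geq3$. For all sufficiently large $n$, the space $\Mgn$ is of general
type and $\Bir(\Mgn)=S_n$.
\end{thm}
\begin{proof}
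Let $r$ be the largest order of the automorphism group of a stable curve of
genus $g$. Let $W$ be an effective Cartier divisor on $\Mbar_g$ whose support
contains all curves with non-trivial automorphisms. The automorphism group of a
stable pointed curve injects into that of its image under $\pi$. So $\Mgn$ is
locally a quotient $Y/H$, where $Y$ is smooth, $|H|\leq r$, and $H$ acts freely
away from the preimage of $W$. Let $V\to\Mgn$ be a resolution which is an
isomorphism away from $\pi^{-1}(W)$.

We claim that $K_V-(K^{st}-r\pi^*W)$ is represented by an effective
$\Q$-divisor which lies over $W$. For sufficiently divisible $k$, a local
generator of $k(K^{st}-r\pi^*W)$ is an $H$-invariant $k$-canonical form $\eta$
on $Y$ whose divisor is the pull-back of $krW$. Let $v$ be the valuation of a
prime divisor of $V$, and let $w$ be a normalized divisorial valuation over $Y$
which lies above $v$, with ramification index $t\leq r$. Since $Y$ is smooth,
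$$t\cdot\operatorname{ord}_v(\eta)=\operatorname{ord}_w(\eta)-k(t-1)
\geq kr\cdot w(W)-k(t-1).$$
If $t>1$, the centre of $w$ is fixed pointwise by a non-trivial element of $H$,
so $w(W)\geq1$. Thus $\operatorname{ord}_v(\eta)\geq0$ in all cases. Away from
$W$ the form $\eta$ does not vanish, and the claim follows.

For $T\subset\{1,\dots,n\}$ consider the class
$$L_T=\pi^*(13\lambda-2\delta-rW)+\sum_{i\in T}\omega_i$$
on $\Mbar_{g,T}$. By (F3) the class $\pi^*\kappa+\frac12\sum_{i\in T}\omega_i$
is big. By (F4) the class
$$\frac12\sum_{i\in T}\omega_i-\frac{|T|}{g(g+1)}\lambda$$
is effective. Since $\lambda$ is big on $\Mbar_g$, there is an integer $m$,
depending only on $g$, such that $L_T$ is big when $|T|=m$. Together with the
claim and (\ref{eq:K}), this shows that $V$ satisfies (\ref{eq:star}) for every
$n>m$. In particular $V$ is of general type.

Choose $N$ such that $N\omega_1$ is a Cartier divisor class on $\Mbar_{g,1}$.
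Then $N\ell(\omega_i)\in\Z$ for every degree function $\ell$ on $V$, and $N$
does not depend on $n$. Let $n\geq m+N(2g-2)$. By (\ref{eq:invariance}),
Lemma~\ref{lem:d} and Lemma~\ref{lem:star}(b), we have $d_i^\varphi(\lambda)=0$
for all $i$ and all $\varphi\in\Bir(V)$. Lemma~\ref{lem:detect} now gives
$\Bir(V)=S_n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cofinite}]
Apply Theorem~\ref{thm:unpointed} for $g\geq53$ and $n=0$,
Theorem~\ref{thm:pointed}(a) for $g\geq22$ and $n\geq1$, and
Theorem~\ref{thm:fixed-genus} for $3\leq g\leq21$. For all but finitely many
pairs $(g,n)$ with $g\geq3$, the space $\Mgn$ is then of general type and
$\Bir(\Mgn)=S_n$. A dominant rational self-map of a variety of general type acts
injectively, and hence bijectively, on each graded piece of the canonical ring.
It is therefore birational.
\end{proof}

\end{document}
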